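\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\Hb}{\overline{H}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Hodge theory on $\ell^p$]{The Cheeger--Gromov vanishing theorem and the Hodge decomposition fail on $\ell^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Cheeger and Gromov, a group with an infinite amenable normal subgroup has no reduced $\ell^2$-cohomology. We show that the $\ell^p$-version of this theorem is false for discrete groups. There is a closed aspherical $6$-manifold whose fundamental group has a normal subgroup $\Z^4$ and non-zero reduced $\ell^p$-cohomology for $4<p<5$, and there are finitely generated counterexamples for every $1<p<2$. We also exhibit a nilpotent group such that, on every contractible simplicial complex on which it acts freely and cocompactly and for every $p\neq2$, the $\ell^p$-Hodge decomposition fails, the Riesz transform on forms is unbounded and the heat semigroup on $1$-forms is not uniformly bounded. This happens although the spectrum of the Hodge Laplacian is independent of $p$.
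\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

On $\ell^2$, the Hodge Laplacian of an infinite simplicial complex splits every form into an exact, a coexact and a harmonic part, and its kernel is the reduced cohomology. Bartmann and Keller \cite{BK} recently initiated the corresponding $\ell^p$-theory. Under uniform subexponential volume growth, they show that the heat semigroup on $\ell^p$ grows more slowly than every exponential and that the spectrum does not depend on $p$, in analogy with \cite{BHK,Ch,Stu}. Among their motivations are $\ell^p$-cohomology, $\ell^p$-Hodge decompositions and Riesz transforms. These depend on the fine behavior of the Laplacian at the spectral value zero. On connected sums they are known to vary with $p$ \cite{CCH}. For contractible complexes with a cocompact group action, however, there are two lines of results which suggest that the $\ell^2$-picture persists.

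The first concerns cohomology. Cheeger and Gromov \cite{CG} proved that the reduced $\ell^2$-cohomology of a group vanishes in all degrees as soon as the group has an infinite amenable normal subgroup. Gromov asked whether the vanishing for amenable groups extends to all $1<p<\infty$ \cite[\S8.$A_1$]{Gr}, see \cite{OTY} for a recent discussion. For large classes of groups with infinite center, vanishing holds for all such $p$ and in all degrees \cite{Gr,Ka}. In degree one it is known for many amenable groups and under various hypotheses on normal subgroups \cite{BMV,Go,T}. Non-unimodular solvable Lie groups can have non-zero reduced $L^p$-cohomology \cite{BR,P}, but they have no lattices.

The second concerns Riesz transforms. On functions, they are bounded for $1<p\le2$ on every complete manifold \cite{CJLL} and for all $1<p<\infty$ on nilpotent covers of finite graphs \cite{I}. On forms, the expected estimates hold in Hardy spaces under volume doubling \cite{AMR}, and in $L^p$ on the Heisenberg groups \cite{MPR}. See \cite{BRo,MWZ} for recent work on other nilpotent groups.

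In this paper, we show that both lines end in degree two. To our knowledge, we give the first discrete groups for which the $\ell^p$-version of the Cheeger--Gromov theorem fails, and the first nilpotent group without an $\ell^p$-Hodge decomposition.

Let $\Sigma$ be a simplicial complex of bounded degree with standard weights, and let $\Sigma_k$ be its set of $k$-simplices. The coboundary operator $\delta$, the boundary operator $\partial$ and the Hodge Laplacian $\Delta=\delta\partial+\partial\delta$ are bounded on every $\ell^p$. The \emph{reduced $\ell^p$-cohomology} is
\[\Hb^k_p(\Sigma)=\{\omega\in\ell^p(\Sigma_k)\mid\delta\omega=0\}\big/\,\overline{\delta\ell^p(\Sigma_{k-1})}.\]
If $\Sigma$ is contractible and a group $G$ acts freely and cocompactly, this is the reduced $\ell^p$-cohomology $\Hb^k_p(G)$ of the group. The definition for arbitrary countable groups is recalled in Section~\ref{s:cohomology}. Throughout, $1<p<\infty$ and $q=p/(p-1)$.

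\begin{theorem}[Torus bundles]\label{thm:torus}
For every $k\geq1$ there is a closed aspherical manifold, a bundle with fiber $\R^{4k}/\Z^{4k}$ over a hyperbolic surface, such that the lift $\Sigma$ of any smooth triangulation to the universal cover satisfies
\[\Hb^2_p(\Sigma)\neq0\quad\text{and}\quad\Hb^{4k}_q(\Sigma)\neq0\qquad\text{for }2k+2<p<2k+3.\]
\end{theorem}

Here $\Z^{4k}$ is normal in the fundamental group, so $\Sigma$ carries no non-zero harmonic $\ell^2$-form. In particular, ``central'' cannot be weakened to ``abelian and normal'' in the results of \cite{Gr,Ka}. A second construction shows that the Cheeger--Gromov theorem does not even extend to a neighborhood of $p=2$.

\begin{theorem}[All exponents below two]\label{thm:below}
For every $1<p_0<2$ there is a finitely generated group $G$ with an infinite abelian normal subgroup such that $\Hb^2_p(G)\neq0$ for all $1<p\leq p_0$.
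\end{theorem}

These groups are not amenable, so we do not answer Gromov's question for amenable groups themselves. For $p>2$ we obtain only the intervals in Theorem~\ref{thm:torus}.

Our third result lies within the setting of \cite{BK}, since the complexes have polynomial growth.

\begin{theorem}[Hodge decomposition and heat semigroup]\label{thm:nil}
There is a torsion-free $2$-step nilpotent group $\Gamma$ of Hirsch length $7$ with the following properties. Let $\Sigma$ be a contractible simplicial complex with a free cocompact action of $\Gamma$, and let $p\neq2$.
\begin{itemize}
\item[(a)] No bounded operator $P$ on $\ell^p(\Sigma_2)$ satisfies $P\delta=\delta$ and $\delta P=0$. In particular, $\overline{\delta\ell^p(\Sigma_1)}$ has no closed complement in $\ell^p(\Sigma_2)$.
\item[(b)] The Riesz transform $(\delta+\partial)\Delta^{-1/2}$ is unbounded on $\ell^p(\Sigma)$.
\item[(c)] On $\ell^p(\Sigma_1)$ one has $\sup_{t>0}\Vert\e^{-t\Delta}\Vert_{p,p}=\infty$.
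\end{itemize}
\end{theorem}

Such complexes arise by triangulating the nilmanifold with fundamental group $\Gamma$. By (c), the bound $C_\varepsilon\e^{\varepsilon t}$ of \cite{BK} cannot be replaced by a constant for any $p\neq2$.

Section~\ref{s:cohomology} collects the facts about cohomology that we use. Section~\ref{s:normal} contains the two constructions of cohomology classes. In Section~\ref{s:nil}, we find a curved quadric in the symbol of the coboundary operator of $\Gamma$, which brings Fefferman's argument for the ball multiplier \cite{F} into play. The three theorems are deduced in Section~\ref{s:complexes}.

The letters $c,C$ in estimates stand for positive constants whose value is irrelevant. All coefficients are complex.

\section{Reduced $\ell^p$-Cohomology}\label{s:cohomology}

\subsection{Groups}
Let a countable group $G$ act cellularly and with finite stabilizers on an acyclic CW complex $E$. Consider the cellular cochains that are $p$-summable on each $G$-orbit of cells, with the topology of $\ell^p$-convergence on each orbit. Then $\Hb^k_p(G)$ is the space of $k$-cocycles modulo the closure of the coboundaries.

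This cochain complex is $\mathrm{Hom}_G(C_*(E),\ell^p(G))$, and $C_*(E)$ is a projective resolution of $\C$ over $\C G$. Homotopy equivalences of resolutions induce continuous maps. Hence $\Hb^k_p(G)$ does not depend on $E$ and is the usual reduced cohomology of $G$ with coefficients in $\ell^p(G)$.

\subsection{Manifolds}
For a Riemannian manifold $X$, let $\Hb^k_p(X)$ be the space of closed $k$-forms in $L^p$ modulo the closure of $\{d\alpha\mid\alpha,d\alpha\in L^p\}$. We use the $L^p$-de Rham theorem \cite{GKS}, see also \cite{BR}: if $X$ is the universal cover of a closed manifold and $\Sigma$ is the lift of a smooth triangulation, then
\begin{equation}\label{deRham}
\Hb^k_p(X)\cong\Hb^k_p(\Sigma).
\end{equation}
Classes are detected by the following standard criterion, cf.~\cite{P}.

\begin{lemma}[Pairing]\label{pairing}
Let $X$ be complete and oriented. Let $\omega\in L^p$ and $z\in L^q$ be smooth closed forms of complementary degrees with $\int_X\omega\wedge z\neq0$. Then the reduced classes of $\omega$ and $z$ are non-zero.
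\end{lemma}
\begin{proof}
Take compactly supported cutoff functions $0\le\chi_j\le1$ with $\chi_j\to1$ pointwise and $\Vert d\chi_j\Vert_\infty\to0$. If $\alpha,d\alpha\in L^p$, then $\int\chi_j\,d\alpha\wedge z=-\int d\chi_j\wedge\alpha\wedge z\to0$. So the continuous functional $\int\cdot\wedge z$ vanishes on all such $d\alpha$, but not on $\omega$. The argument for $z$ is symmetric.
\end{proof}

\section{Cohomology in the Presence of Abelian Normal Subgroups}\label{s:normal}

\subsection{The Case of Torus Bundles}
Let $\Hy=\{\tau=x+iy\mid y>0\}$ and
\[g=g(\tau)=\begin{pmatrix}y^{1/2}&xy^{-1/2}\\0&y^{-1/2}\end{pmatrix}.\]
We write points of $X_n=\Hy\times(\R^2)^n$ as $(\tau,v_1,\dots,v_n)$ with $v_j=(s_j,t_j)$, and we use the metric $y^{-2}(dx^2+dy^2)+\sum_j|g^{-1}dv_j|^2$. An orthonormal coframe is
\[\frac{dx}{y},\quad\frac{dy}{y},\quad A_j=y^{-1/2}(ds_j-x\,dt_j),\quad B_j=y^{1/2}dt_j,\]
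and the volume element is $y^{-2}dx\,dy\,dv$. The group $(\R^2)^n\rtimes\SL$ acts transitively by isometries, so $X_n$ is complete. The aim of this subsection is the next theorem.

\begin{theorem}\label{thm:Xn}
Let $n\geq2$ and $n+2<p<n+3$. Then $\Hb^2_p(X_n)\neq0$ and $\Hb^{2n}_q(X_n)\neq0$.
\end{theorem}

The closed $2$-form will be an average of Thom forms of submanifolds $\Hy\times L$, where $L$ is an affine subspace of codimension two. None of these forms decays. Their average does, because the submanifolds move apart.

We recall the Thom form of the zero section of $X_1$, cf.~\cite[\S6]{BT}. The map $(h,r)\mapsto(h\cdot i,rhe_1)$ identifies $\SL\times(0,\infty)$ with the complement of the zero section, and $r=|g^{-1}v|$. Let $\alpha$ be the $\mathfrak{so}(2)$-component of the Maurer--Cartan form, normalized to have integral one over $\mathrm{SO}(2)$. Then $d\alpha$ is a constant multiple of the area form of $\Hy$. Choose a smooth non-decreasing function $\lambda$ which equals $-1$ near $0$ and vanishes on $[1,\infty)$. Then
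\[U=d(\lambda(r)\alpha)\]
extends to a smooth closed $\SL$-invariant form on $X_1$, supported in $\{r\le1\}$. It is bounded, because $\SL$ acts cocompactly on this set. Its restriction to each fiber $\{\tau\}\times\R^2$ is a probability measure.

For $c\in\R^2$ and $w=(w_2,\dots,w_n)\in\R^{n-1}$, put $v_w=v_1+\sum_{j\ge2}w_jv_j$ and
\[\pi_{c,w}:X_n\to X_1,\qquad(\tau,v)\mapsto(\tau,v_w-c).\]
Let $\mu$ be normalized Lebesgue measure on $\{|c|\le\frac1{10},\,|w|\le\frac1{10}\}$. We obtain a smooth closed $2$-form
\[\omega=\int\pi_{c,w}^*U\,d\mu(c,w).\]

\begin{lemma}\label{omega}
If $p>n+2$, then $\omega\in L^p$.
\end{lemma}
\begin{proof}
The maps $\pi_{c,w}$ are $2$-Lipschitz. Hence
\[|\omega|(\tau,v)\le C\mu\{(c,w)\mid|g^{-1}(v_w-c)|\le1\}.\]
Fix $\tau$ at distance $\ell$ from $i$. The ellipse $\{u\mid|g^{-1}u|\le1\}$ has semi-axes $R=\e^{\ell/2}$ and $1/R$. Rotations of $\R^2$ preserve $\mu$ and $dv$. So, to integrate the right hand side over $v$, we may assume that the ellipse lies in $[-R,R]\times[-1/R,1/R]$.

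Write $s=(s_j)$, $t=(t_j)$ and $\tilde w=(1,w)$ for the resulting vectors in $\R^n$. For fixed $w$, the admissible $c$ have measure at most $C/R$, and there are none unless $|s\cdot\tilde w|\le2R$ and $|t\cdot\tilde w|\le2$. Thus the right hand side is at most $CR^{-1}F(s/R,t)$, where
\[F(s,t)=\big|\{w\mid|w|\le1,\ |s\cdot\tilde w|\le2,\ |t\cdot\tilde w|\le2\}\big|.\]
For $w$ in this set and $1\le a\le2$, the points $u=a\tilde w$ fill a set of volume at least $F(s,t)$, on which $|u|^2+(s\cdot u)^2+(t\cdot u)^2\le40$. With $T=1+ss^\top$, this gives
\[F(s,t)\le C\int_{\R^n}\e^{-|u|^2-(s\cdot u)^2-(t\cdot u)^2}du=C'(\det T)^{-1/2}(1+t^\top T^{-1}t)^{-1/2}.\]
We substitute $t=T^{1/2}t'$ and use $\det T=1+|s|^2$ to get
\[\Vert F\Vert_p^p\le C\int_{\R^n}(1+|s|^2)^{(1-p)/2}ds\int_{\R^n}(1+|t'|^2)^{-p/2}dt',\]
which is finite as $p>n+1$. Therefore $\int|\omega|^p(\tau,v)\,dv\le CR^{n-p}$, and
\[\Vert\omega\Vert_p^p\le C\int_0^\infty\e^{(n-p)\ell/2}\sinh\ell\,d\ell<\infty.\qedhere\]
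\end{proof}

For the dual form we decompose in the frequency $\xi\in\R^2$ of the variable $v_1$. Each $\xi$ is contracted along the vertical ray $x=-\xi_2/\xi_1$, $y\to0$, and we let its contribution follow this ray. Fix smooth compactly supported probability densities $\varphi$ on $\{1<\xi_1<2,\ |\xi_2|<1\}$, $\kappa$ on $(-1,1)$, and $\psi$ on the unit ball of $\R^{2n-2}$. Put
\[\sigma=\frac{x\xi_1+\xi_2}{y},\qquad a_j=s_j-xt_j,\qquad b_j=y^{1/2}t_j.\]
For fixed $\xi$, we regard $\sigma$ as a function on $\Hy$, so that
\[\theta_\xi=\kappa(\sigma)\,d\sigma=\kappa(\sigma)\Big(\xi_1\frac{dx}y-\sigma\frac{dy}y\Big)\]
is a closed $1$-form. We define
\[\gamma=\int\varphi(\xi)\,\e^{i\xi\cdot v_1}\,\theta_\xi\,d\xi,\qquad\nu=\psi(a_2,b_2,\dots,a_n,b_n)\bigwedge_{j=2}^nda_j\wedge db_j.\]
The form $\nu$ is closed. Let $\chi$ be a smooth function of $y$ which equals $1$ for $y\le1$ and $0$ for $y\geq2$. We obtain a smooth closed $2n$-form
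\[z=d(\chi\gamma\wedge\nu)=d(\chi\gamma)\wedge\nu.\]

\begin{lemma}\label{z}
If $p<n+3$, then $z\in L^q$.
\end{lemma}
\begin{proof}
Let $y\le2$. Then $\gamma=0$ unless $|x|\le3$. We have
\begin{equation}\label{phase}
\xi\cdot v_j=\xi_1a_j+\sigma yt_j,\qquad d(\xi\cdot v_1)=y^{1/2}(\xi_1A_1+\sigma B_1).
\end{equation}
Since $\theta_\xi$ is closed, $d\gamma$ is obtained by inserting $i\,d(\xi\cdot v_1)\wedge{}$ into the integral defining $\gamma$. We change variables from $\xi$ to $(\xi_1,\sigma)$, which produces a factor $y$. The amplitudes $\varphi(\xi_1,y\sigma-x\xi_1)\kappa(\sigma)$ are supported in a fixed compact set, and all their derivatives are bounded uniformly for $|x|\le3$, $y\le2$. Integration by parts gives
\[|\gamma|\le CyW,\qquad|d\gamma|\le Cy^{3/2}W,\qquad W=(1+|a_1|+y|t_1|)^{-3}.\]
Hence $|d(\chi\gamma)|\le Cy^{3/2}W$. Moreover, $\int W^qdv_1=C/y$.

Next, $da_j=y^{1/2}(A_j-b_j\,dx/y)$ and $db_j=B_j+b_j\,dy/(2y)$. So $|\nu|\le Cy^{(n-1)/2}$, and for fixed $\tau$ the form $\nu$ is supported on a set of $(v_2,\dots,v_n)$ of measure $Cy^{-(n-1)/2}$. Altogether,
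\[\Vert z\Vert_q^q\le C\int_0^2y^{\frac{3q}2-1+\frac{(n-1)(q-1)}2}\frac{dy}{y^2}=C\int_0^2y^{\frac{(n+2)(q-1)-1}2}\frac{dy}y.\]
This is finite, because $q-1=1/(p-1)>1/(n+2)$.
\end{proof}

It remains to show that the two forms intersect.

\begin{proof}[Proof of Theorem \ref{thm:Xn}]
By Lemmas~\ref{omega} and~\ref{z}, the form $\omega\wedge z$ is integrable. For $0<\varepsilon\le1/100$, the form $\omega\wedge\chi\gamma\wedge\nu$ has compact support in $\{y\ge\varepsilon\}$. Indeed, $\chi\gamma$ confines $\tau$, then $\nu$ confines $v_2,\dots,v_n$, and then $\omega$ confines $v_1$. By Stokes' theorem,
\[\int_{\{y\ge\varepsilon\}}\omega\wedge z=\pm\int_{\{y=\varepsilon\}}\omega\wedge\gamma\wedge\nu.\]
On $\{y=\varepsilon\}$ we have $\theta_\xi=\kappa(\sigma)\xi_1\varepsilon^{-1}dx$, which is a probability measure in $x$. Because of the factor $dx$, only the restriction of $\pi_{c,w}^*U\wedge\nu$ to the fibers contributes. This is a probability measure in $v$, as one sees by integrating first over $v_1$. Up to sign, the boundary integral is therefore the mean of $\e^{i\xi\cdot v_1}$ with respect to a probability measure in $(\xi,x,c,w,v)$.

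On the support of this measure, $|\sigma|\le1$ and $v_w=c+gu$ with $|u|\le1$. By \eqref{phase},
\[\xi\cdot v_1=\xi\cdot c+\varepsilon^{1/2}(\xi_1u_1+\sigma u_2)-\sum_{j\geq2}w_j(\xi_1a_j+\varepsilon^{1/2}\sigma b_j).\]
Each of the three terms has modulus at most $3/10$, so $\cos(\xi\cdot v_1)\geq1/2$. Letting $\varepsilon\to0$, we obtain $|\int\omega\wedge z|\geq1/2$, and Lemma~\ref{pairing} applies.
\end{proof}

\subsection{The Case of Buildings}
We now start from a cohomology class of a hyperbolic building and extend the acting group by a module in such a way that the class survives.

Let $M$ be the vector space over $\mathbb{F}_2$ with basis $e_1,e_2,\dots$, and let $M_r$ be the span of $e_1,\dots,e_r$, with $M_0=0$. Define $a_0\in\Aut(M)$ by
\[e_{r+1}\mapsto e_{r+2},\qquad e_{r+2}\mapsto e_{r+1}+e_{r+2}\]
for all even $r\geq0$. Define $a_1$ by the same rule for all odd $r$ and by $a_1e_1=e_1$. We read the index of $a_r$ modulo $2$. Then $a_r$ has order three, preserves $M_r$, and permutes cyclically the three subgroups strictly between $M_r$ and $M_{r+2}$. Put $S=\{1,a_0,a_0^2,a_1,a_1^2\}$.

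Let $m\geq3$, $n=10m$ and
\[Q_0=\langle x_i,\ i\in\Z/n\mid x_i^m,\ [x_i,x_{i+1}]\rangle.\]
This group acts properly and cocompactly on Bourdon's building $Y$ \cite{Bo}, a contractible $2$-complex of $n$-gons. Its faces, edges and vertices are the elements $g\in Q_0$, the cosets $g\langle x_i\rangle$ and the cosets $g\langle x_i,x_{i+1}\rangle$. With the orientations inherited from one polygon, $\delta1_e=\sum_{g\in e}1_g$ for every edge $e$.

Let $|g|$ be the least number of factors $x_i^j$ needed to write $g$. Each edge contains exactly one element of minimal length, and its other $m-1$ elements are longer by one. Therefore the Steinberg function, cf.~\cite{DDJO}, satisfies
\begin{equation}\label{Steinberg}
\sum_{g\in e}z(g)=0\quad\text{for all edges }e,\qquad\text{where }z(g)=(1-m)^{-|g|}.
\end{equation}

We let a subgroup of $Q_0$ act on $M$. Label the $5m$ even indices $i$ by the pairs $(s,k)\in S\times\Z/m$. For $i=(s,k)$, let $\phi_i:\Z/m\to\Aut(M)$ take the value $1$ at $k$ and the value $s$ elsewhere. Define a right action of $Q_0$ on $\Aut(M)\times\Z/m$ by letting the odd generators act trivially and by setting
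\[(F,l)\cdot x_i=(F\phi_i(l)^{-1}\phi_i(l+1),\,l+1)\]
for even $i$. The relations hold, since the product for $x_i^m$ telescopes and each commutator involves an odd generator.

Write $(1,0)\cdot g=(f(g),\epsilon(g))$. Then $\epsilon$ is a homomorphism, and its kernel $Q$ has index $m$. We have $f(\gamma g)=f(\gamma)f(g)$ for $\gamma\in Q$, $g\in Q_0$, and
\begin{equation}\label{steer}
f(gx_i^j)=f(g)s\qquad\text{for }i=(s,\epsilon(g)),\quad1\le j<m.
\end{equation}
In other words, every face has an edge across which all neighbors differ from it by a prescribed $s\in S$.

\begin{theorem}\label{thm:building}
The group $G=M\rtimes_fQ$ is finitely generated. If $10m<(m-1)^{q-1}$, then $\Hb^2_p(G)\neq0$.
\end{theorem}

For a cell $\sigma$ of $Y$, let $M_r(\sigma)$ be the finite subgroup generated by the $f(g)M_r$, where $g$ runs over the faces containing $\sigma$. Let $E_r$ be the quotient of $M\times Y$ in which $\{v\}\times\sigma$ and $\{v'\}\times\sigma$ are identified whenever $v-v'\in M_r(\sigma)$. The group $G$ acts on $E_r$ with finite stabilizers and finitely many orbits of cells. There are equivariant projections $\pi:E_r\to E_{r+1}$, and $E_0=M\times Y$.

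A finitely supported cochain on $E_r$ is a finite sum of terms $u\otimes\sigma$, where $u$ is a finitely supported $M_r(\sigma)$-invariant function on $M$. In this notation, $\pi^*$ is the inclusion and $\delta(u\otimes e)=\sum_{g\in e}u\otimes g$.

\begin{lemma}[Gaining invariance]\label{push}
For every finitely supported $2$-cochain $\omega$ on $E_r$, there are finitely supported cochains $\beta$ on $E_r$ and $\omega'$ on $E_{r+1}$ with $\omega=\delta\beta+\pi^*\omega'$.
\end{lemma}
\begin{proof}
We may assume $\omega=u\otimes g$, with $u$ invariant under $f(g)M_r$. Let $\mathcal{A}_N$ denote averaging over the finite subgroup $f(g)N$. The Brauer relation of the Klein four-group $M_{r+2}/M_r$ reads
\[u=\sum_{s\in\langle a_r\rangle}\mathcal{A}_{sM_{r+1}}u-2\mathcal{A}_{M_{r+2}}u.\]
It holds because a non-trivial character of this group is trivial on exactly one of its three subgroups of order two. Adding the last term to the summand for $s=1$, we get $u=\sum_{s\in\langle a_r\rangle}u_s$, where $u_s$ is finitely supported and invariant under $f(g)sM_{r+1}$.

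Let $e(s)=g\langle x_i\rangle$ with $i=(s,\epsilon(g))$. By \eqref{steer} and $sM_r=M_r$, we have $M_r(e(s))=f(g)M_r\subseteq f(g)sM_{r+1}$. So $\beta=\sum_su_s\otimes e(s)$ is a cochain on $E_r$, and
\[\omega-\delta\beta=-\sum_{s}\sum_{g'\in e(s),\,g'\neq g}u_s\otimes g'.\]
By \eqref{steer} again, $M_{r+1}(g')=f(g)sM_{r+1}$ in each term. Thus the right hand side is a cochain on $E_{r+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:building}]
By \eqref{steer}, the set $f(Q_0)$ contains the group generated by $a_0,a_1$. Hence the vectors $f(g)e_1$, $g\in Q_0$, span $M$. They lie in finitely many $Q$-orbits, and $Q$ is finitely generated. So $G$ is finitely generated.

Let $E$ be the mapping telescope of $E_0\to E_1\to\cdots$. It is a $G$-complex with finite stabilizers. As the $M_r$ exhaust $M$, the direct limit of the chain complexes of the $E_r$ is the chain complex of $Y$. Therefore $E$ is acyclic and computes $\Hb^2_p(G)$.

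Let $\omega_0$ be the indicator function of the face $(0,1)$ of $E_0$. Lemma~\ref{push} yields inductively finitely supported cochains with $\omega_r=\delta\beta_r+\pi^*\omega_{r+1}$. Let $\omega$ be the $2$-cochain on $E$ which equals $\omega_r$ on $E_r$ and $\beta_r(e)$ on the suitably oriented cell $e\times[r,r+1]$. The identity just stated says that $\delta\omega$ vanishes on the $3$-cells over $[r,r+1]$. So $\omega$ is a cocycle, finitely supported on each orbit of cells.

At most $(n(m-1))^l$ elements of $Q_0$ have length $l$. Thus
\[\Vert z\Vert_q^q\le\sum_{l\ge0}\big(10m(m-1)^{1-q}\big)^l<\infty.\]
Hence $\eta\mapsto\sum_gz(g)\eta(0,g)$ is a continuous functional on the $2$-cochains of $E$. It vanishes on coboundaries by \eqref{Steinberg}, the sums being absolutely convergent. Its value at $\omega$ is $1$.
\end{proof}

\section{The Coboundary Operator of a Nilpotent Group}\label{s:nil}

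Let $\Gamma$ be generated by $a_1,\dots,a_4$ and central elements $c_1,c_2,c_3$, subject to
\begin{gather*}
[a_1,a_2]=c_1,\qquad[a_1,a_4]=c_2,\qquad[a_2,a_3]=c_2^{-1},\\
[a_3,a_4]=c_3,\qquad[a_1,a_3]=[a_2,a_4]=1.
\end{gather*}
It is a central extension of $\Z^4$ by $\Z^3$. In this section we show that, at low frequencies, its coboundary operator is governed by the function
\[h(\eta)=\eta_4-\eta_2\eta_3,\qquad\eta\in\R^4.\]

\subsection{Multipliers along a Quadric}
Let $\mathcal{M}_p(\R^d)$ be the space of Fourier multipliers of $L^p(\R^d)$. Its norm is invariant under complex conjugation and invertible affine changes of variables, its closed balls are weak-$\ast$-compact in $L^\infty$, and $\mathcal{M}_p=\mathcal{M}_q$. We also use two results of de Leeuw \cite{dL}. The restriction of a continuous multiplier to a subspace is a multiplier. A multiplier of $\ell^p(\Z^d)$, viewed as a periodic function, lies in $\mathcal{M}_p(\R^d)$ with the same norm.

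The next lemma is a variant of a theorem of Kenig and Tomas \cite{KT}. After a symmetrization, its proof is the argument of Fefferman and Meyer \cite{F}.

\begin{lemma}\label{kakeya}
Let $p\neq2$ and let $m\in L^\infty(\R^4)$ be real. Suppose that for some $A>B$ and $\varepsilon,R>0$, almost everywhere, $m\geq A$ on $\{|h|\le\varepsilon\}$ and $m\le B$ on $\{|h|\geq R\}$. Then $m\notin\mathcal{M}_p(\R^4)$.
\end{lemma}
\begin{proof}
Suppose $m\in\mathcal{M}_p$, where we may assume $p<2$. The affine maps
\[\eta\mapsto\eta+(r,s,t,t\eta_2+s\eta_3+st)\]
form an abelian group whose orbits are the level sets of $h$. By the Markov--Kakutani theorem, we may assume $m=\varphi\circ h$ with $\varphi$ bounded and not constant.

The set of $\varphi$ with $\varphi\circ h\in\mathcal{M}_p$ is invariant under translations, dilations by non-zero reals and convolution with $L^1(\R)$. The Fourier transform of our $\varphi$ has a non-zero point in its support. So we may arrange that $\varphi(0)=1$ and $\varphi(x)=\langle k(t),\e^{-itx}\rangle$ for a distribution $k$ supported in $[1.9,2]$.

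By restriction and scaling, the functions $m_\lambda(\eta)=\varphi(\eta_2-\eta_1^2/\lambda^2)$ are bounded in $\mathcal{M}_p(\R^2)$. For $a\in\R$ and $\lambda\to\infty$,
\[m_\lambda(\eta+\lambda^2(a,a^2))\to\varphi(\eta\cdot(-2a,1)).\]
We apply the Marcinkiewicz--Zygmund inequality for $m_\lambda$ to modulations of functions $f_j\in C_c^\infty(\R^2)$ and use Fatou's lemma. This gives
\begin{equation}\label{meyer}
\Big\Vert\Big(\sum_j|T_jf_j|^2\Big)^{1/2}\Big\Vert_p\le C\Big\Vert\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\Vert_p,
\end{equation}
where $T_jf(v)=\langle k(t),f(v-tn_j)\rangle$ and the $n_j$ are arbitrary vectors with second coordinate $1$.

By Besicovitch's construction \cite[Chapter~X, \S1]{St}, for every $\theta>0$ there are $N$ rectangles $R_j$ of size $1\times N^{-1}$ with $|\bigcup R_j|<\theta$ whose translates $R_j+2e_j$ are disjoint. Here $e_j$ is a unit vector along the long side of $R_j$. We keep at least $N/100$ of them whose $e_j$ lie in one arc of length $2\pi/100$, and we rotate this arc to be centered at $(0,1)$. Then we can take $n_j=l_je_j$ with $1\le l_j\le1.01$.

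Choose $0\le f_j\le1$ equal to $1$ on $R_j$, such that the union of the supports has measure less than $\theta$ and $\sum\Vert f_j\Vert_2^2\le2$. For $v$ in the middle half of $R_j+2e_j$ and $1.8\le t\le2.1$, we have $v-tn_j\in R_j$. Hence $T_jf_j(v)=\varphi(0)=1$. By H\"older's inequality, \eqref{meyer} implies $200^{-1/p}\le C\sqrt2\,\theta^{1/p-1/2}$, which is false for small $\theta$.
\end{proof}

\subsection{Symbols}
For $\xi\in\R^4$, let $\C_\xi$ be the representation of $\Gamma$ given by $a_j\mapsto\e^{i\xi_j}$ and $c_k\mapsto1$. An element $a\in\C\Gamma$ acts on it by a scalar $a(\xi)$, and on $\ell^p(\Gamma)$ by left convolution. The next lemma is a form of the transference principle \cite{CW}. We will apply it to matrices entry by entry.

\begin{lemma}[Transference]\label{transfer}
There is a linear contraction $T\mapsto\widehat T$ from $\mathcal{B}(\ell^p(\Gamma))$ to $\mathcal{M}_p(\R^4)$ such that $\widehat1=1$ and $\widehat{aTb}(\xi)=a(\xi)\widehat T(\xi)b(\xi)$ for $a,b\in\C\Gamma$.
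\end{lemma}
\begin{proof}
Identify $\Gamma$ with the set $\Z^4\times\Z^3$ by means of a section, and let $F_N=[-N,N]^3\cap\Z^3$. For finitely supported $f$ on $\Z^4$, put $J_N^pf=f\otimes|F_N|^{-1/p}1_{F_N}$. Let $\bar a$ be the image of $a\in\C\Gamma$ in $\C\Z^4$. Since $(F_N)$ is a F\o lner sequence, $\Vert aJ_N^pf-J_N^p\bar af\Vert_p\to0$, and the same holds for $q$.

Along a free ultrafilter, define $\langle\overline Tf,f'\rangle=\lim_N\langle TJ_N^pf,J_N^qf'\rangle$. Then $\overline T$ is an operator on $\ell^p(\Z^4)$ of norm at most $\Vert T\Vert$, with $\overline1=1$ and $\overline{aTb}=\bar a\overline T\bar b$. Averaging the conjugates of $\overline T$ by translations with an invariant mean on $\Z^4$ preserves these properties and produces a convolution operator. Let $\widehat T$ be its multiplier.
\end{proof}

The ring $\Z\Gamma$ is Noetherian. So the chain complex of the presentation above, including the relators $[a_i,c_k]$ and $[c_k,c_l]$, extends to a resolution $F_*$ of $\Z$ by finitely generated free modules. Let $\delta_k(\xi)$ be the differentials of $\mathrm{Hom}_\Gamma(F_*,\C_\xi)$. For $\xi\notin2\pi\Z^4$ this complex is exact. Indeed, all terms $H^i(\Z^4,H^j(\Z^3)\otimes\C_\xi)$ of the Hochschild--Serre spectral sequence vanish, as $\Z^4$ acts trivially on $H^j(\Z^3)$.

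Put $u_j=\e^{i\xi_j}-1$. A $1$-cochain is a vector $v=(\alpha,\zeta)\in\C^4\times\C^3$, and $\ran\delta_0(\xi)=\C(u,0)$. By Fox calculus, $y=\delta_1(\xi)v$ has the coordinates
\begin{align*}
y_{12}&=u_1\alpha_2-u_2\alpha_1-\zeta_1,&y_{23}&=u_2\alpha_3-u_3\alpha_2+\zeta_2,\\
y_{13}&=u_1\alpha_3-u_3\alpha_1,&y_{24}&=u_2\alpha_4-u_4\alpha_2,\\
y_{14}&=u_1\alpha_4-u_4\alpha_1-\zeta_2,&y_{34}&=u_3\alpha_4-u_4\alpha_3-\zeta_3
\end{align*}
on the six displayed relators, $y'_{ik}=u_i\zeta_k$ on $[a_i,c_k]$, and $0$ on $[c_k,c_l]$. We denote the corresponding basis vectors by $\mathbf{e}_{ij}$ and $\mathbf{e}'_{ik}$, and we set
\begin{equation}\label{sk}
s_k(\xi)=\inf_{v\notin\ran\delta_{k-1}(\xi)}\frac{|\delta_k(\xi)v|}{\dist(v,\ran\delta_{k-1}(\xi))}.
\end{equation}
In particular, $s_0(\xi)=|u|$. We magnify the symbol with the affine maps
\[\xi_\rho(\eta)=(\rho+\rho^2\eta_1,\ \rho^{3/2}\eta_2,\ \rho^{3/2}\eta_3,\ \rho^2\eta_4).\]

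\begin{lemma}[Low frequencies]\label{symbol}
Let $\xi=\xi_\rho(\eta)$ and $h=h(\eta)$. As $\rho\to0$, the following hold locally uniformly in $\eta$, with absolute constants $c,C$.
\begin{itemize}
\item[(a)] Every $y\in\ran\delta_1(\xi)$ satisfies $|y_{24}|\le(|h|+o(1))|y|$.
\item[(b)] The space $\ran\delta_1(\xi)$ contains a vector $ih\,\mathbf{e}_{24}+\mathbf{e}'_{11}+o(1)$.
\item[(c)] One has $c|h|-o(1)\le\rho^{-2}s_1(\xi)\le C(1+|h|)$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $w_j=u_j/u_1$ for $j=2,3,4$. Then $u_1=i\rho(1+o(1))$, $w_j=o(1)$ and
\[D:=(w_2w_3-w_4)/u_1=ih+o(1).\]
Modulo $\ran\delta_0(\xi)$, we may assume $\alpha_1=0$. The left column of equations then reads
\[u_1\alpha_2=y_{12}+\zeta_1,\qquad u_1\alpha_3=y_{13},\qquad u_1\alpha_4=y_{14}+\zeta_2.\]
Inserting this into the right column, we obtain $\zeta_2=w_3\zeta_1+O(|y|)$, $\zeta_3=w_3\zeta_2+O(|y|)$ and
\[y_{24}=w_2(y_{14}+\zeta_2)-w_4(y_{12}+\zeta_1)=Du_1\zeta_1+o(|y|).\]
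Since $u_1\zeta_1=y'_{11}$, this proves (a). It also shows that $|Du_1\zeta_1|\le2|y|$ and $|v|\le C\rho^{-1}(|y|+|\zeta_1|)$. Hence $s_1(\xi)\geq c\rho^2|D|/(1+\rho|D|)$, which is the lower bound in (c).

Now take $\alpha=(0,1,0,w_3)$ and $\zeta=(u_1,u_3,u_3w_3)$. Then $y_{24}=u_1^2D$, and the other $y_{ij}$ vanish. Further, $y'_{11}=u_1^2$, and the other $y'_{ik}$ are $o(\rho^2)$. This gives (b). It also gives the upper bound in (c), since $\dist(v,\C(u,0))\to1$.
\end{proof}

\section{Results for Simplicial Complexes and Groups}\label{s:complexes}

We can now deduce the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:torus}]
We use the classical Kuga fiber varieties. Let $\mathcal{O}\cong\Z^4$ be an order in a quaternion division algebra over $\mathbb{Q}$ which splits over $\R$. Then $\mathcal{O}$ is a lattice in $\mathrm{Mat}_2(\R)=(\R^2)^2$, and its units of norm one form a cocompact lattice in $\SL$ \cite[Chapter~IV]{V}. Let $\Lambda$ be a torsion-free subgroup of finite index in this unit group. It preserves $\mathcal{O}$ under left multiplication.

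Hence $\mathcal{O}^k\rtimes\Lambda$ acts freely, properly and cocompactly by isometries on the contractible manifold $X_{2k}$. The quotient is a torus bundle over $\Lambda\backslash\Hy$. Theorem~\ref{thm:Xn} with $n=2k$ and \eqref{deRham} give the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:below}]
The dual exponent $q_0$ of $p_0$ exceeds $2$. So there is $m$ with $10m<(m-1)^{q-1}$ for all $q\geq q_0$, and Theorem~\ref{thm:building} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
Let $\Gamma$ be the group of Section~\ref{s:nil}. After choosing representatives of the orbits of simplices, $\delta$, $\partial$ and $\Delta$ are matrices over $\Z\Gamma$. Both $C_*(\Sigma)$ and $F_*$ are free resolutions of finite type. Thus there are cochain maps $\Phi$ from the cochains of $F_*$ to those of $\Sigma$ and $\Psi$ in the opposite direction, and homotopies $H,H'$, all given by matrices over $\Z\Gamma$, with
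\begin{equation}\label{homotopy}
\Psi\Phi=1-\delta H-H\delta,\qquad\Phi\Psi=1-\delta H'-H'\delta.
\end{equation}

(a) Suppose that $P$ exists. By \eqref{homotopy}, $P'=\Psi P\Phi+\delta H$ is a bounded operator on $\mathrm{Hom}_\Gamma(F_2,\ell^p(\Gamma))$ with $P'\delta=\delta$ and $\delta P'=0$. Lemma~\ref{transfer} yields a matrix $\Pi(\xi)$ of multipliers such that, for some $K\geq 1$ and almost all $\xi$,
\[\Vert\Pi(\xi)\Vert\le K,\qquad\Pi(\xi)\delta_1(\xi)=\delta_1(\xi),\qquad\delta_2(\xi)\Pi(\xi)=0.\]
By exactness, $\Pi(\xi)$ is a projection onto $\ran\delta_1(\xi)$. Let $m_\rho(\eta)$ be the diagonal entry of $\Pi(\xi_\rho(\eta))$ at $\mathbf{e}_{24}$. We apply Lemma~\ref{symbol}(a) to $\Pi\mathbf{e}_{24}$, and we use that $\Pi$ fixes the vector in Lemma~\ref{symbol}(b). This gives
\[|m_\rho|\le K|h|+o(1),\qquad|h|\,|1-m_\rho|\le K+o(1).\]
The functions $\mathrm{Re}(1-m_\rho)$ are bounded in $\mathcal{M}_p(\R^4)$. A weak-$\ast$ limit point as $\rho\to0$ is at least $2/3$ on $\{|h|\le1/(3K)\}$ and at most $1/3$ on $\{|h|\geq3K\}$. This contradicts Lemma~\ref{kakeya}. A closed complement of $\overline{\delta\ell^p(\Sigma_1)}$ would give a bounded projection onto this space, and such a projection would be an operator $P$ as above.

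(b) If the Riesz transform were bounded on $\ell^p$, so would be its blocks $\partial\Delta^{-1/2}$ from degree two to degree one and $\delta\Delta^{-1/2}$ from degree one to degree two. Their composition is the orthogonal projection of $\ell^2(\Sigma_2)$ onto $\overline{\ran\delta}$. By density of the finitely supported forms, its extension $P$ to $\ell^p$ would satisfy $P\delta=\delta$ and $\delta P=0$, contrary to (a).

(c) Define $s_k^\Sigma(\xi)$ as in \eqref{sk}, with $C_*(\Sigma)$ in place of $F_*$. The symbols of $\Phi,\Psi,H,H'$ are bounded in $\xi$. As in \cite{GS}, it follows from \eqref{homotopy} that every $k$-cochain $v$ of $\Sigma$ with values in $\C_\xi$ satisfies
\[\dist(v,\ran\delta)\le C\dist(\Phi\Psi v,\ran\delta)+C|\delta v|\le C(1+s_k(\xi)^{-1})|\delta v|.\]
By symmetry, $1+1/s_k^\Sigma$ and $1+1/s_k$ are comparable. The smallest eigenvalue $\lambda(\xi)$ of the symbol $\Delta(\xi)$ on $1$-forms is $\min(s_0^\Sigma,s_1^\Sigma)^2$. Since $s_0(\xi_\rho(\eta))=\rho(1+o(1))$, Lemma~\ref{symbol}(c) yields
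\[ch^2-o(1)\le\rho^{-4}\lambda(\xi_\rho(\eta))\le C(1+h^2).\]

Suppose that the heat semigroup is uniformly bounded on $\ell^p(\Sigma_1)$. The exponential series converges in norm, so Lemma~\ref{transfer} sends $\e^{-t\Delta}$ to $\e^{-t\Delta(\xi)}$. Consequently, the functions
\[\eta\mapsto\operatorname{tr}\exp\big(-\rho^{-4}\Delta(\xi_\rho(\eta))\big)\]
are bounded in $\mathcal{M}_p(\R^4)$. Every weak-$\ast$ limit point $m$ as $\rho\to0$ satisfies
\[\e^{-C(1+h^2)}\le m\le C\e^{-ch^2},\]
which again contradicts Lemma~\ref{kakeya}.
\end{proof}

\end{document}
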